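\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\eps{\varepsilon}
\def\fg{\mathfrak g}
\def\fl{\mathfrak l}
\def\fk{\mathfrak k}
\def\fm{\mathfrak m}
\def\fz{\mathfrak z}
\def\su{\mathfrak{su}}
\def\cS{\mathcal S}
\def\bd{\mathbf d}
\def\bD{\mathbf D}
\def\Spin{\mathrm{Spin}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title[The tail of the BFSS ground state]{The tail of the threshold bound state of the BFSS matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the behaviour at infinity of the normalizable ground state of the $SU(N)$ BFSS matrix model, for every $N\geq2$. The probability that the matrices have size larger than $R$ is equivalent to an explicit multiple of $R^{-9}$, so the moments are finite exactly below order nine. At leading order the state splits into two smaller bound states, and we compute the weight of every splitting. The proof combines a Born--Oppenheimer reduction near the commuting matrices with a superadiabatic intertwining operator whose defect is the Euler class of $S^6$.
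\end{abstract}

\maketitle
\tableofcontents

\section{Motivation and results}

\subsection{About the ground state of the BFSS model}

We study the maximally supersymmetric matrix quantum mechanics, which regularizes the supermembrane (\cite{dWHN}) and was proposed in \cite{BFSS} as a description of M-theory.

Let $G=SU(N)$ and $\fg=\su(N)$, with scalar product $-\tr XX'$ and orthonormal basis $(e_A)$. Let $\gamma_1,\dots,\gamma_9$ be anticommuting symmetric involutions of $\R^{16}$. For a Euclidean space $E$, we denote by $\cS(E)$ the irreducible Hermitian Clifford module of $E\otimes\R^{16}$, with $c(w)^*=c(w)$ and $c(w)^2=|w|^2$. A skew-symmetric endomorphism $T$ of $E\otimes\R^{16}$ acts on it by $\sigma(T)=\frac14\sum c(Tw_m)c(w_m)$, where $(w_m)$ is an orthonormal basis. This gives actions of $G$ and $\Spin(9)$ on $\cS(\fg)$. A \emph{state} is a $G$-equivariant function $\fg^9\to\cS(\fg)$. For $\eps\in\C^{16}$ and $\lambda>0$, the supercharges
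\begin{equation}\label{eq:Q}
Q^\lambda_\eps=-i\sum_{j,A}c(e_A\otimes\gamma_j\eps)\,\partial_{X_{jA}}+\lambda\sum_{j<k}c([X_j,X_k]\otimes\gamma_j\gamma_k\eps)
\end{equation}
satisfy $(Q^\lambda_\eps)^2=(\eps\cdot\eps)H^\lambda$ on states, where
\begin{equation}\label{eq:H}
H^\lambda=-\Delta+\lambda^2\sum_{j<k}|[X_j,X_k]|^2+2i\lambda\,\sigma\Big(\sum_j\ad X_j\otimes\gamma_j\Big).
\end{equation}
The spectrum of $H^1$ is $[0,\infty)$ (\cite{dWLN}), and its bottom is an eigenvalue.

\begin{theorem}[\cite{OAI}]\label{thm:known}
For every $N\geq2$, the kernel of $H^1$ in the space of square-integrable states has dimension one.
\end{theorem}

The case $N=2$ goes back to \cite{Yi,SS,SS2,HH}. We use this theorem as an input, and denote by $\chi_N$ a unit vector of the kernel, with $\chi_1=1$. It is $\Spin(9)$-invariant, since this group has no nontrivial character.

In the absence of a gap, one expects $\chi_N$ to decay like a power. For $N=2$, formal solutions at infinity were constructed by Halpern and Schwartz \cite{HS} and by Fr\"ohlich, Graf, Hasler, Hoppe and Yau \cite{FGHHY}. They decay like the inverse ninth power of the distance. This leads to the prediction that the moments of $|\chi_N|^2$ are finite exactly below order nine; see Polchinski \cite{Pol}, and Lin and Yin \cite{LY} for a proposed asymptotic form when $N\geq3$.

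The coefficient of the tail has received attention recently. For $N=2$, the state was computed numerically in \cite{MSY,BL,SZ}; see also \cite{Thr}. Sanjurjo and Zikopoulos \cite{SZ} relate the coefficient to the three-graviton coupling, and explain how supersymmetry ties it to the one-loop interaction. Herderschee and Maldacena \cite{HM} had obtained that coupling from the matrix model by a duality argument. To our knowledge, neither the sharp decay nor the nonvanishing of the tail had been proved for general $N$. We prove both and compute the coefficients.

\subsection{Flat directions and clusters}

The quartic potential in \eqref{eq:H} vanishes on commuting matrices, that is, on configurations of $N$ points of $\R^9$. Two clusters of $a$ and $b$ points, with $a+b=N$, correspond to $X_j=z_jh$, where $z\in\R^9$ and
\[
h=\frac{i}{\sqrt{abN}}\operatorname{diag}(b\,\mathrm{Id}_a,-a\,\mathrm{Id}_b).
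\]
We write $\mu=ab/N$ for their reduced mass. Their relative motion is described by a function of $z$ with values in $\cS(\R)=\mathbf{44}\oplus\mathbf{84}\oplus\mathbf{128}$, where $\mathbf{44}$ is the representation of $\Spin(9)$ on traceless symmetric tensors (\cite{dWHN,FGHHY}). The vectors fixed by $\Spin(8)$ form a line, contained in $\mathbf{44}$. Hence every invariant function is a radial multiple of the unit vector
\[
Y(z)=\sqrt{\tfrac98}\Big(\frac{z\otimes z}{|z|^2}-\frac19\mathrm{Id}\Big).
\]

\subsection{Born--Oppenheimer strategy}

Our starting point is the method of Benedetto \cite{Ben} for a magnetic field vanishing on a curve. There, one rescales the transverse variable near the zero locus and regards the operator as having an operator-valued symbol. The spectral projector of the transverse operator is then replaced by a superadiabatic one (\cite{BFKRV}), which gives the effective operator beyond the leading order.

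Here the zero locus is the stratified set of commuting matrices, and the transverse operator is a supersymmetric oscillator. Setting
\[
\lambda=R^3,\qquad U_R\psi(X)=R^{9\dim\fg/2}\psi(RX),
\]
we have $Q^\lambda_\eps U_R=R\,U_RQ^1_\eps$, so large distances correspond to the semiclassical limit $\lambda\to\infty$. At leading order the clusters move freely. This picture is well known (\cite{SS,KS,Kom}, and \cite{Qi} for scattering theory), and we prove it in the form we need. It gives the exponent nine.

The coefficient only appears at relative order $\lambda^{-3}$. To reach this order, we write one supercharge as an equivariant de Rham differential, in the spirit of \cite{MNS}. The superadiabatic map can then be written in closed form, through restriction and fibre integration.

\subsection{Main results}

\begin{theorem}\label{thm:main}
For every $N\geq2$,
\[
\lim_{R\to\infty}R^9\int_{|X|>R}|\chi_N|^2\,dX=210\,\sqrt N\,\sum_{a=1}^{N-1}\big(a(N-a)\big)^{3/2}.
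\]
In particular, for $s\geq0$, the moment $\int|X|^s|\chi_N|^2\,dX$ is finite if and only if $s<9$.
\end{theorem}

This follows from a description of the state itself. For a function $f:\R^9\to\cS(\R)$, let $I_\lambda^{a,b}f$ be the state in which two clusters are in their ground states, the off-diagonal blocks are in their oscillator ground state, and the relative motion is given by $f$ (see Section \ref{subsect:eff}).

\begin{theorem}\label{thm:channels}
There are constants $c_{a,b}$ such that, as $R\to\infty$,
\[
R^{9/2}U_R\chi_N-\sum_{\substack{a+b=N\\ a\geq b\geq1}}\frac{c_{a,b}}{1+\delta_{ab}}\,I^{a,b}_\lambda\big(|z|^{-9}Y\big)\longrightarrow0\quad\text{in }L^2_{\rm loc}(\fg^9\setminus0),
\]
and
\begin{equation}\label{eq:c}
|c_{a,b}|^2=\frac{315^2}{8\pi^4}\,N^2\Big(\frac{ab}{N}\Big)^{3/2}.
\end{equation}
\end{theorem}

In terms of the distance $r=\mu^{-1/2}|z|$ between the clusters, the density is proportional to $N^5(ab)^{-3}r^{-18}$. This is the dependence on the longitudinal momenta that one expects from the light-cone three-graviton vertex. That interpretation is not used in the proof.

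\subsection{Organization of the article}

Section \ref{sect:red} contains the leading-order reduction and a Hardy inequality. In Section \ref{sect:decay} we prove that the coefficients $c_{a,b}$ exist. The superadiabatic map is built in Section \ref{sect:super}. In Section \ref{sect:coef} we derive a recursion for $|c_{a,b}|^2$ and solve it. Appendix \ref{app} collects the properties of the fermionic vacuum.

\section{Reduction near the flat directions}\label{sect:red}

In this section $\fg$ may be any direct sum of algebras $\su(n)$. Its ground state $\chi_\fg$ is the product of the $\chi_n$, and we set $\chi_\fg^\lambda=U_R\chi_\fg$. Tensor products of Clifford modules are graded, and scalar products are antilinear on the left. We write $\psi_\lambda\approx\psi'_\lambda$ when the difference tends to $0$ in $L^2_{\rm loc}(\fg^9\setminus0)$.

We abbreviate $Q=Q^\lambda_\eps$ for a real unit spinor $\eps$. This operator is essentially self-adjoint, and $e^{itQ}$ propagates at speed one (\cite{Ch}). For a real invariant function $\theta$ we have $|[Q,\theta]\psi|=|\nabla\theta||\psi|$. Moreover, \eqref{eq:H} gives
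\begin{equation}\label{eq:bochner}
\|\nabla\psi\|^2+\lambda^2\sum_{j<k}\big\||[X_j,X_k]|\psi\big\|^2\leq\|Q\psi\|^2+C\lambda\big\||X|^{1/2}\psi\big\|^2.
\end{equation}

\subsection{Tubular coordinates}

Let $\fl\neq\fg$ be a Levi subalgebra, that is, a block-diagonal one. We write $\fl=\fz\oplus\fk$, with $\fz$ the centre and $\fk$ semisimple. Let $L$ be the corresponding connected group and $\Gamma=N_G(L)/L$. The space $\fm=\fl^\perp$ is a sum of root planes $P_\alpha$, on which a diagonal matrix $h$ acts by $\alpha(h)J$, with $J^2=-1$. We set
\[
Z=\fz^9,\qquad Z^{\rm reg}=\{z\in Z:\ \alpha(z)\in\R^9\setminus0\text{ for all }P_\alpha\subset\fm\}.
\]
The nonzero commuting tuples form the disjoint union of the strata $G\cdot Z^{\rm reg}$, indexed by the conjugacy classes of $\fl$. The normal space to the stratum at $z$ is $\fk^9\oplus N_z$, where
\[
N_z=\fm^9\ominus[\fm,z]=\bigoplus_\alpha P_\alpha\otimes\alpha(z)^\perp.
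\]
Let $z$ range over a $\Gamma$-invariant relatively compact open subset of $Z^{\rm reg}$, and set
\[
T=\{z+x+y:\ x\in\fk^9,\ y\in N_z,\ |x|,|y|<2\delta|z|\}.
\]
For small $\delta$, the map $G\times_LT\to\fg^9$ covers a tubular neighbourhood, with group $\Gamma$. When $\dim\fz=1$, one value of $\delta$ works for all $z\neq0$. Let $j$ be the Jacobian integrated over $G/L$. At $x=y=0$ it equals $\operatorname{vol}(G/L)\prod_\alpha|\alpha(z)|^2$. We represent a state by the $L$-equivariant function
\[
\tilde\psi(z,x,\eta)=\lambda^{-2\dim\fm}\,(j^{1/2}\psi)(z+x+\lambda^{-1/2}\eta).
\]

At $X\in T$, any $e\in\fg^9$ splits as $t(e)+[a(e),X]$, with $t(e)$ tangent to $T$ and $a(e)\in\fm$. By equivariance, $\partial_e$ acts on $\tilde\psi$ as
\begin{equation}\label{eq:deriv}
\partial_{t(e)}+\sigma(\ad a(e))-\tfrac12\partial_{t(e)}\log j.
\end{equation}
At $y=0$ we have $t(e)=e$ for $e\in\fl^9$, and $t(e)\in N_z$ for $e\in\fm^9$. Therefore $Q$ becomes
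\begin{equation}\label{eq:normal}
Q_\fl+\lambda^{1/2}A(z,x)+B,
\end{equation}
with the following terms.
\begin{itemize}
\item $Q_\fl=D_\eps+Q_\fk$ is the supercharge of $\fl$. The free supercharge $D_\eps$ of $\fz$ acts through the connection induced on the subbundle $N$.
\item $A(z,x)$ collects the derivatives along $e\in\fm^9$, with $t(e)$ frozen at $y=0$, and the commutators linear in $y$. It is symmetric, linear in $(\eta,\partial_\eta)$, and linear in the Clifford generators of $\fm$.
\item $B$ is the sum of $\sum_{j<k}c([\eta_j,\eta_k]\otimes\gamma_j\gamma_k\eps)$, of a bounded smooth matrix, and of a first-order operator in $(z,x,y)$ with coefficients $O(|y|)$.
\end{itemize}

\subsection{The transverse oscillator}

Consider the functions on $\fm^9$ that are constant along $[\fm,z]$ and equivariant under $\exp\fz$. On them, the linearization $A_{z,\eps}$ of \eqref{eq:Q} at $z$ has square $(\eps\cdot\eps)H_z$, where
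\[
H_z=-\Delta_\eta+\sum_\alpha|\alpha(z)|^2|\eta_\alpha^\perp|^2+2i\sigma\Big(\sum_j\ad z_j\otimes\gamma_j\Big)
\]
and $\eta_\alpha^\perp$ is the component in $P_\alpha\otimes\alpha(z)^\perp$. Each root plane contributes $16|\alpha(z)|$ to the bosonic ground energy. By Lemma \ref{lem:vac}, it contributes $-16|\alpha(z)|$ to the fermionic one. So the kernel of $H_z$ in $L^2(N_z;\cS(\fm))$ is spanned by
\begin{equation}\label{eq:Omega}
\Omega_z(\eta)=\prod_\alpha\Big(\frac{|\alpha(z)|}{\pi}\Big)^4e^{-|\alpha(z)||\eta_\alpha^\perp|^2/2}\;\omega\Big(\frac{\alpha(z)}{|\alpha(z)|}\Big).
\end{equation}
This vector is fixed by the maximal torus, hence by $L$. It is $\Spin(9)$-equivariant and satisfies $\langle\Omega_z,\nabla_z\Omega_z\rangle=0$.

The operator $A(z,0)$ is $A_{z,\eps}$ restricted to $N_z$. The difference $A(z,x)-A(z,0)$ is $O(|x|)$ relative to the norm $\|g\|_1=\|\eta g\|+\|\nabla_\eta g\|$. For small $\delta$, the operator $A(z,x)$ on $\exp\fz$-equivariant functions thus has a single eigenvalue near $0$, which is simple. Since $A$ is odd, its spectrum is symmetric, and this eigenvalue is $0$.

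Let $\Omega=\Omega(z,x)$ be the normalized projection of $\Omega_z$ on $\ker A(z,x)$. It is an even Schwartz function, smooth and $L$-equivariant in $(z,x)$. Its first derivatives at $x=0$ are orthogonal to $\Omega_z$, and
\begin{equation}\label{eq:gap}
\|g\|+\|g\|_1\leq C\|A(z,x)g\|\qquad\text{for }g\perp\Omega(z,x).
\end{equation}

\begin{lemma}\label{lem:apriori}
Let $\delta$ be small and $\lambda$ large. If $\psi$ is smooth and compactly supported in the tube, and $\tilde\psi=\Omega u+\psi^\perp$ is the fibrewise orthogonal decomposition, then
\[
\|\nabla_zu\|+\|Q_\fk u\|+\lambda^{1/2}\|\psi^\perp\|\leq C(\|Q\psi\|+\|\psi\|).
\]
\end{lemma}

\begin{proof}
The anticommutator of $Q_\fl$ and $A$ only involves first derivatives of $A$ in $(z,x)$. These are odd on $\cS(\fm)$, so their mean in $\Omega$ vanishes. By \eqref{eq:gap}, the quadratic form of the anticommutator is $O(\|A\tilde\psi\|\|\psi\|)$. Hence
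\[
\|(Q_\fl+\lambda^{1/2}A)\tilde\psi\|^2\geq\|Q_\fl\tilde\psi\|^2+\tfrac\lambda2\|A\tilde\psi\|^2-C\|\psi\|^2.
\]
On the support we have $|\eta|\leq C\delta\lambda^{1/2}$, so
\[
\|\eta\tilde\psi\|+\||\eta|^2\tilde\psi\|\leq C\|\psi\|+C(1+\delta\lambda^{1/2})\|A\tilde\psi\|.
\]
Applying \eqref{eq:bochner} to $|y|\psi$ gives $\||y|\nabla\psi\|\leq C(\delta\|Q\psi\|+\|\psi\|+\|\eta\tilde\psi\|)$. These constants do not depend on $\delta$, so the contribution of $\|A\tilde\psi\|$ to $\|B\tilde\psi\|$ can be absorbed. Finally, $Q_\fl u=\langle\Omega,Q_\fl\tilde\psi\rangle+O(\|\psi\|)$ and $\|Q_\fl u\|^2=\|\nabla_zu\|^2+\|Q_\fk u\|^2$.
\end{proof}

\subsection{The effective supercharge}\label{subsect:eff}

The next three propositions are proved together, by induction on $\dim\fg$. In the first two we may therefore use Proposition \ref{prop:hardy} for $\fk$. With \eqref{eq:bochner}, it shows that $|x|\chi_\fk$, $\nabla\chi_\fk$ and $|[x_j,x_k]|\chi_\fk$ are square-integrable.

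Let $\zeta$ be a cutoff equal to $1$ on $[0,\delta/2]$ and supported in $[0,\delta]$. For $f\in C_c^\infty(Z^{\rm reg};\cS(\fz))$, let $I_\lambda f$ be the state obtained from
\[
\tilde\psi=\zeta(|x|/|z|)\,\zeta(|y|/|z|)\,f(z)\otimes\chi_\fk^\lambda(x)\otimes\Omega_z(\eta)
\]
by summing over the sheets of the covering. Changing $\zeta$ modifies it by $O(\lambda^{-1/3})$ in $L^2$. We use the same formula for homogeneous functions $f$.

An element $w\in\Gamma$ maps $\chi_\fk\otimes\Omega_z$ to a constant multiple of $\chi_\fk\otimes\Omega_{wz}$, because both are parallel on the connected set $Z^{\rm reg}$. Let $f\mapsto wf$ be the natural action twisted by this character. Then
\begin{equation}\label{eq:gram}
\langle I_\lambda f,I_\lambda f'\rangle\longrightarrow\sum_{w\in\Gamma}\langle f,wf'\rangle,
\end{equation}
and states built on different strata are asymptotically orthogonal.

\begin{proposition}\label{prop:quasi}
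There is a smooth state $\hat I_\lambda f$, supported within distance $o(1)$ of the support of $I_\lambda f$, such that in $L^2$
\[
\hat I_\lambda f=I_\lambda f+O(\lambda^{-1/6}),\qquad Q^\lambda_\eps\hat I_\lambda f=I_\lambda D_\eps f+O(\lambda^{-1/6})\quad\text{for every }\eps.
\]
\end{proposition}

\begin{proof}
Fix a real $\eps$ and apply \eqref{eq:normal} to $f\chi^\lambda_\fk\Omega(z,x)$, with the cutoffs. Each factor $x$ costs $\lambda^{-1/3}$, each factor $y$ costs $\lambda^{-1/2}$, and $\partial_x$ costs $\lambda^{1/3}$. The result is
\[
(D_\eps f)\chi^\lambda_\fk\Omega_z+M(z)(f\chi_\fk^\lambda)+O(\lambda^{-1/6}).
\]
Here $M(z)$ is a matrix-valued Schwartz function of $\eta$, made of the terms of order one at $x=0$.

\smallskip
\textit{Step 1: the component of $M(z)$ along $\Omega_z$ vanishes.} The derivatives of $\Omega$ are orthogonal to $\Omega_z$. The Gaussian mean of $[\eta_j,\eta_k]$ is zero. The first-order terms of $B$ with $e\in\fm^9$ are odd on $\cS(\fm)$. For $e\in\fk^9$ we have $t(e)=e$. For $e\in Z$, the horizontal lift of $e$ differs from $e$ by an element of $[\fm,z]$ of size $O(|y|)$, so it differs from $t(e)$ by $O(|y|^2)$ at $x=0$.

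There remain the last two terms of \eqref{eq:deriv} at $X=z$. Set $n_\alpha=\alpha(z)/|\alpha(z)|$. The map $a$ vanishes on $[\fm,z]^\perp$, and $a(e\otimes n_\alpha)=Je/|\alpha(z)|$ for a unit vector $e\in P_\alpha$. The part of $\sigma(\ad Je)$ that is odd on $\cS(\fm)$ is
\[
\tfrac12\sum_{h,s}c([Je,h]\otimes s)\,c(h\otimes s),
\]
where $h$ and $s$ run over orthonormal bases of $\fl$ and $\R^{16}$. We have $\langle Je,[Je,h]\rangle=0$ and $\langle e,[Je,h]\rangle=\langle\alpha^\sharp,h\rangle$, where $\alpha^\sharp$ is the vector dual to $\alpha$. By \eqref{eq:twopoint}, the mean of the $\sigma$-terms is therefore
\[
-i\sum_\alpha|\alpha(z)|^{-1}c(\alpha^\sharp\otimes\gamma(n_\alpha)\eps),\qquad\gamma(n)=\sum n_j\gamma_j.
\]
Only the $\fz$-components of the $\alpha^\sharp$ survive in this sum, by $L$-invariance. For the same reason $\nabla_x\log j=0$, and the term in $\nabla_y\log j$ is odd on $\cS(\fm)$. Since $\nabla_z\log j=2\sum_\alpha\alpha^\sharp\otimes n_\alpha/|\alpha(z)|$, the Jacobian term cancels the sum.

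\smallskip
\textit{Step 2: correction.} We add $-\lambda^{-1/2}A(z,0)^{-1}M(z)(f\chi^\lambda_\fk)$, again with the cutoffs. This cancels $M$ up to $O(\lambda^{-1/6})$. So there is $r_\eps=O(\lambda^{-1/3})$ with $Q_\eps^\lambda(I_\lambda f+r_\eps)=I_\lambda D_\eps f+O(\lambda^{-1/6})$.

We fix, for the rest of the article, a real even Schwartz function $F$ with $F(0)=1$ and Fourier transform supported in $[-1,1]$. Then $\hat I_\lambda f=F(\lambda^{-1/6}\sqrt{H^\lambda})I_\lambda f$ has the stated properties, by the spectral theorem and finite propagation speed.
\end{proof}

\subsection{Profiles and a Hardy inequality}

Let $\psi_\lambda$ be bounded in $L^2_{\rm loc}(\fg^9\setminus0)$. Along a subsequence, it has on each stratum a $\Gamma$-invariant \emph{profile} $u_\fl$, defined by $\langle u_\fl,f\rangle=\lim\langle\psi_\lambda,I_\lambda f\rangle$. By \eqref{eq:gram} and Bessel's inequality, for every invariant $\theta\in C_c(\fg^9\setminus0)$,
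\begin{equation}\label{eq:bessel}
\sum_\fl|\Gamma|^{-1}\|\theta u_\fl\|^2\leq\liminf\|\theta\psi_\lambda\|^2.
\end{equation}

\begin{proposition}\label{prop:profile}
Suppose that $\psi_\lambda$ is smooth and that $Q\psi_\lambda$ is also bounded in $L^2_{\rm loc}(\fg^9\setminus0)$. Then the profiles of $Q_\eps^\lambda\psi_\lambda$ are the $D_\eps u_\fl$, in the sense of distributions on $Z\setminus0$. Moreover, $\|\theta\psi_\lambda\|^2$ converges to the left side of \eqref{eq:bessel}.
\end{proposition}

\begin{proof}
On $Z^{\rm reg}$, the first claim follows from Proposition \ref{prop:quasi}. The complement of $Z^{\rm reg}$ is a union of subspaces of codimension nine. It can be removed by cutoffs whose gradients tend to $0$ in $L^2_{\rm loc}$, so the equation extends.

Let $\nu$ be a weak limit of $|\psi_\lambda|^2dX$. By \eqref{eq:bochner}, it is carried by the strata. Let $\mathcal K\subset Z^{\rm reg}$ be compact and $\Gamma$-invariant. Apply Lemma \ref{lem:apriori} to $\theta\psi_\lambda$, where $\theta$ is smooth, supported in the tube, and equal to $1$ on $G\cdot\mathcal K$. Write $u=f_\lambda(z)\chi_\fk^\lambda+u'$ with $u'\perp\chi_\fk^\lambda$. Proposition \ref{prop:hardy} for $\fk$, rescaled, gives
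\[
\|u'\|_{L^2(|x|<r)}\leq C(r+\lambda^{-1/3}).
\]
The functions $f_\lambda$ are bounded in $H^1$, so they converge to $\theta u_\fl$ in $L^2$. Letting $\lambda\to\infty$, then $r\to0$, then shrinking $\theta$, we get $\nu(G\cdot\mathcal K)\leq|\Gamma|^{-1}\int_{\mathcal K}|u_\fl|^2$. Together with \eqref{eq:bessel}, this proves the second claim.
\end{proof}

\begin{proposition}\label{prop:hardy}
Let $\lambda=1$. Then $\langle X\rangle\chi_\fg\in L^2$, and $\|\langle X\rangle^{-1}\psi\|\leq C\|Q\psi\|$ for every $\psi\perp\chi_\fg$ in the domain of $Q$.
\end{proposition}

\begin{proof}
Fix $\tau>0$. For large $\lambda$, every state supported in $\{e^{-\tau}\leq|X|\leq e^\tau\}$ satisfies $\|Q^\lambda\psi\|^2\geq10\||X|^{-1}\psi\|^2$. Otherwise, Proposition \ref{prop:profile} would give compactly supported profiles with
\[
\sum|\Gamma|^{-1}\||z|^{-1}u_\fl\|^2=1,\qquad\sum|\Gamma|^{-1}\|\nabla u_\fl\|^2\leq10.
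\]
This is impossible, since the Hardy constant in dimension at least nine is at least $49/4$. We rescale and use the IMS formula with a partition of unity in $\log|X|$, whose error is $C\tau^{-2}|X|^{-2}$. For $\lambda=1$ we obtain
\begin{equation}\label{eq:ext}
3\,\||X|^{-1}\psi\|\leq\|Q\psi\|\qquad\text{if $\psi$ vanishes on a large fixed ball.}
\end{equation}

Suppose that $Q\psi=0$ and $\langle X\rangle^{-1}\psi\in L^2$. Let $m$ vanish on that ball and equal $\min(|X|,n)^2$ outside a slightly larger one. Then \eqref{eq:ext} gives
\[
3\||X|^{-1}m\psi\|\leq2\||X|^{-1}m\psi\|+C.
\]
Letting $n\to\infty$ shows that $\langle X\rangle\psi\in L^2$.

If the second claim failed, there would be $\psi_n\perp\chi_\fg$ with $\|\langle X\rangle^{-1}\psi_n\|=1$ and $Q\psi_n\to0$. By \eqref{eq:ext} and Rellich's theorem, a subsequence converges in the weighted norm. By the previous paragraph, the limit is a nonzero element of the kernel orthogonal to $\chi_\fg$. This contradicts Theorem \ref{thm:known}.
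\end{proof}

\section{Decay of the ground state}\label{sect:decay}

\subsection{States as differential forms}\label{subsect:forms}

Write $\R^{16}=\mathbb O\otimes\R^2$. Let $o_1,\dots,o_7$ be the imaginary octonion units, acting by left multiplication, with structure constants $o_{jkl}$. We choose
\[
\gamma_k=o_k\otimes\begin{pmatrix}0&1\\-1&0\end{pmatrix}\ (k\leq7),\quad\gamma_8=1\otimes\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\gamma_9=1\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Set $s=(1,i)/\sqrt2$, $\eps_0=1\otimes s/\sqrt2$ and $\Phi=X_8+iX_9$. The operators
\[
dX_{kA}\wedge=\tfrac1{\sqrt2}\,c(e_A\otimes o_k\otimes s),\qquad d\bar\Phi_A\wedge=-i\sqrt2\,c(e_A\otimes1\otimes\bar s)
\]
identify $\cS(\fg)$ with the exterior algebra on the orthonormal family $dX_{kA}$, $\frac12d\bar\Phi_A$. States become invariant forms on $\fg^9$, taken modulo the ideal generated by $d\Phi$. Substitution in \eqref{eq:Q} gives
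\begin{equation}\label{eq:d}
\bd:=Q^\lambda_{\eps_0}=e^{-\lambda W}\,d_V\,e^{\lambda W},\qquad d_V=d+i\lambda\,\iota_V,
\end{equation}
where $V$ is the complex vector field $[\Phi,X]$ and
\[
W=-\sum_{j<k<l\leq7}o_{jkl}\langle[X_j,X_k],X_l\rangle.
\]
We have $\bd^2=0$ and $\bd\bd^*+\bd^*\bd=H^\lambda$. We write $\bd_\fl$ and $\bD$ for the same operator built on $\fl$ and on $\fz$.

The element $\gamma_8\in\Spin(9)$ maps $\eps_0$ to $\bar\eps_0$. It acts on states by a unitary operator $\mathsf R$ exchanging $\bd$ and $\bd^*$.

The rotation $\Phi\mapsto e^{it}\Phi$ multiplies the generators $dX_{kA}$ by $e^{-it/2}$ and $d\bar\Phi_A$ by $e^{it/2}$. It therefore acts on $1\in\cS(E)$ by $e^{3it\dim E/2}$. Taking $t=2\pi$, we see that the degree of $\chi_n$ has the parity of $n^2-1$.

\subsection{Periods of a two-cluster tail}

From now on $\fg=\su(N)$. On the stratum with two blocks $a\geq b$, we write $z=(p,\varphi)\in\R^7\times\C$ and
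\[
v=\bar\varphi\;dp_1\wedge\dots\wedge dp_7\wedge\tfrac12d\bar\varphi.
\]
Then $\bD^*v=0$, and $\mathsf Rv$ is the $0$-form $\varphi$ up to a phase.

Both are $\Gamma$-invariant. Indeed, $\Gamma$ is trivial unless $a=b$. In that case the exchange of the blocks multiplies $\chi_a\otimes\chi_a$ by $(-1)^{a^2-1}$. It multiplies $\Omega$ by $(-1)^{a^2}$, as one reads off the $0$-form component in Lemma \ref{lem:vac}. So it acts on profiles as minus the pull-back by $z\mapsto-z$.

We fix a radial function $\theta$ equal to $1$ for $|X|\leq1$ and to $0$ for $|X|\geq2$, and set $\theta_R=\theta(\cdot/R)$.

\begin{lemma}\label{lem:period}
Let $u=c|z|^{-9}Y$ satisfy $\bD u=0$, and set $q=\langle v,d\theta\wedge u\rangle_{L^2(\R^9)}$. Then $\int_{S^8}\varphi^ju\wedge d\varphi$ vanishes for $j=0,2$. For $j=1$ its modulus is
\[
|q|=\frac{16\pi^4}{315\sqrt2}\,|c|.
\]
\end{lemma}

\begin{proof}
The unit top form wedged with $d\varphi$ is Lebesgue measure up to a phase. So $|q|=|\int_{S^8}\varphi u\wedge d\varphi|$ by Stokes' formula. We deform $S^8$ into $\R^7\times\{|\varphi|=1\}$, where only the coefficient of $dp_1\wedge\dots\wedge dp_7$ contributes. This vector spans the space of weight $e^{-2it}$ in $\cS(\R)$, so it is the square of a unit null vector of the $(8,9)$-plane. Up to a phase, its coefficient in $u$ is thus $\frac{3c}{4\sqrt2}\bar\varphi^2|z|^{-11}$. Finally,
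\[
\int_{\R^7}\frac{\bar\varphi^2\,dp}{(|p|^2+|\varphi|^2)^{11/2}}=\frac{32\pi^3}{945\,\varphi^2}.\qedhere
\]
\end{proof}

\subsection{Existence of the tail}

\begin{proposition}\label{prop:tail}
The convergence in Theorem \ref{thm:channels} holds for some constants $c_{a,b}$. The profiles $u_{a,b}=c_{a,b}|z|^{-9}Y$ are annihilated by every $D_\eps$.
\end{proposition}

\begin{proof}
Set $\chi^{(R)}=R^{9/2}U_R\chi_N$ and, for $j,k\geq0$,
\[
m_j=\|\chi^{(2^j)}\|_{L^2(1<|X|<2)},\qquad M_k=\max\Big(1,\ \sup_j16^{-(j-k)_+}m_j\Big).
\]
By Proposition \ref{prop:hardy}, $m_j=O(2^{7j/2})$. So the supremum is attained, and $M_k\leq M_{k+1}\leq16M_k$.

\smallskip
\textit{Step 1: the possible profiles.} The family $\chi^{(2^k)}/M_k$ is locally bounded. By Proposition \ref{prop:profile}, its profiles along any subsequence are $\Spin(9)$-invariant and annihilated by all $D_\eps$. In particular they are harmonic on $Z\setminus0$. Their norm on $\{r<|z|<2r\}$ is $O(r^{-9/2})$ for $r\leq1$ and $O(r^{-1/2})$ for $r\geq1$.

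Homogeneous harmonic functions of angular degree $\ell$ have norms $r^{\ell+\dim Z/2}$ or $r^{2-\ell-\dim Z/2}$ on these shells. Hence the profiles vanish when $\dim Z\geq18$, and are multiples of $|z|^{-9}Y$ when $\dim Z=9$.

Let $q(R)$ be the vector with components $\langle I^{a,b}_\lambda((d\theta\wedge)^*v),\chi^{(R)}\rangle$. Proposition \ref{prop:profile} and Lemma \ref{lem:period} now give
\begin{equation}\label{eq:blow}
m_{k-1}=m_k+o(M_k),\qquad m_k\leq C|q(2^k)|+o(M_k).
\end{equation}

\smallskip
\textit{Step 2: the flux is almost conserved.} Let $2^k\leq R\leq2^{k+1}$ and $1\leq t\leq2$. Since $v$ is homogeneous of degree one, the components of $q(tR)-q(R)$ are $\langle I_\lambda\bD^*((\theta-\theta_t)v),\chi^{(R)}\rangle$. As $\bd\chi^{(R)}=0$, Proposition \ref{prop:quasi} yields
\begin{equation}\label{eq:flux}
|q(tR)-q(R)|\leq CR^{-1/2}M_k.
\end{equation}

\smallskip
\textit{Step 3: conclusion.} Suppose that $M_k=16^{k-j}m_j$ for some $j>k$, with $k$ large. Then $M_j=m_j$, so $m_{j-1}\geq m_j/2$ by \eqref{eq:blow}. This gives $M_k\geq8M_k$, which is absurd. Therefore $M_k=\max(1,m_0,\dots,m_k)$ for large $k$.

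Summing \eqref{eq:flux} from a large index and using \eqref{eq:blow}, we find $m_k\leq C+M_k/2$. So $M_k$ is bounded, and $q(R)$ converges by \eqref{eq:flux}. Step 1 applies to $\chi^{(R)}$ along any sequence, and the limit of $q(R)$ determines the profiles. The strong convergence follows from Proposition \ref{prop:profile} and \eqref{eq:gram}.
\end{proof}

We set $q_{a,b}=\langle v,d\theta\wedge u_{a,b}\rangle$. By Lemma \ref{lem:period}, formula \eqref{eq:c} is equivalent to
\begin{equation}\label{eq:q}
|q_{a,b}|^2=16\pi^4N^2\mu^{3/2}.
\end{equation}

\section{A superadiabatic map and its defect}\label{sect:super}

We fix $a\geq b$ and the corresponding subalgebra $\fl$. On $\fm$ we have $\ad h=\mu^{-1/2}J$, and $J$ makes $\fm$ a complex space of dimension $ab$. We work over the cone
\[
\mathcal B=\{z+x\in\fl^9:\ |x|<2\delta|z|\}.
\]
Let $\Lambda$ be the action of $i\lambda\Phi\in\fl\otimes\C$ on this complex space. For small $\delta$, it is invertible where $|\varphi|>|z|/4$.

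\subsection{Construction}

\subsubsection{Two local intertwiners}

Since $[\fm,\fm]\subset\fl$, for $X\in\mathcal B$ and $y\in\fm^7$ the function $W_2(X,y)=W(X+y)-W(X)$ is quadratic in $y$. At $x=0$ it equals $-\frac12\sum o_{jkl}\,p_l\langle[h,y_j],y_k\rangle$. For $p\neq0$, its negative eigenspace is
\[
E_p=\fm\otimes_\C T_{p/|p|}S^6\subset N_z.
\]
Here $TS^6$ carries the almost complex structure given, up to a fixed sign, by the cross product. Where $|p|>|z|/4$, we have $W_2\leq-|z||y|^2/C$ on $E$.

For a smooth state $w$, we define
\[
P_1w=C_1\lambda^{-ab}(\det\Lambda)^{-3}\,w|_{\mathcal B},\qquad P_2w=C_2\lambda^{-ab}\int_{E/\mathcal B}e^{\lambda W_2}w,
\]
where $|\varphi|>|z|/4$ and $|p|>|z|/4$ respectively. The first map is a pull-back of forms, and the second a fibre integral. The constants are fixed below.

The field $V$ is tangent to $\mathcal B$ and to $E$, and $\det\Lambda$ is an invariant holomorphic function of $\Phi$. By \eqref{eq:d}, it follows that $\bd_\fl P_j=P_j\bd$.

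From now on we insert the cutoff $\zeta(|y|/|z|)$ in all fibre integrals. This only adds to our identities fibre integrals carrying a factor $e^{-\lambda|z|^3/C}$. We call these terms negligible and omit them.

\subsubsection{Comparison on the overlap}

We use the standard proof of the localization formula (\cite[Section 7.2]{BGV}). Give $E$ the connection $\nabla$ induced by a unitary connection of $TS^6$, with curvature $\Theta$. The $1$-form $\xi=-\langle\Lambda y,\nabla y\rangle$ is $L$-invariant, so $d_V^2\xi=0$. The degree-zero part of $d_V\xi$ is $-|\Lambda y|^2$. Set
\[
\beta=\frac{\xi}{d_V\xi}=-\int_0^\infty\xi\,e^{t\,d_V\xi}\,dt.
\]
In the Gaussian integral $\int_{E/\mathcal B}e^{d_V\xi}$, only the terms $-\langle\Lambda\nabla y,\nabla y\rangle$ and $-\langle\Lambda y,(\Lambda+\Theta)y\rangle$ contribute. It therefore equals $C_3\det_E(\Lambda+\Theta)^{-1}$, with $C_3\neq0$. For an invariant form $g$ on $E$, compactly supported in the fibres, we integrate the $t$-derivative of $\int_{E/\mathcal B}e^{t\,d_V\xi}g$ and get
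\[
\int_{E/\mathcal B}g-\frac{C_3\,g|_{\mathcal B}}{\det_E(\Lambda+\Theta)}=d_V\int_{E/\mathcal B}\beta\wedge g+\int_{E/\mathcal B}\beta\wedge d_Vg.
\]

The forms $\tr\Theta$, $\tr\Theta^2$ and $\tr\Theta^3-3\det\Theta$ are exact on $S^6$. Expanding the logarithm of the determinant gives
\[
{\det}_E(\Lambda+\Theta)^{-1}=(\det\Lambda)^{-3}\big(1-\tr(\Lambda^{-3})\det\Theta+d_V\beta'\big).
\]
Here $\beta'$ is a sum of $(2j-1)$-forms on $S^6$, multiplied by invariant holomorphic functions of $\Lambda$ of degree $-j$, with $1\leq j\leq3$. We choose $C_1=C_2C_3$ and set
\[
Sw=C_2\lambda^{-ab}\int_{E/\mathcal B}\beta\wedge e^{\lambda W_2}w+\beta'\wedge P_1w.
\]
Then $P_2-P_1=-\tr(\Lambda^{-3})\det\Theta\wedge P_1+\bd_\fl S+S\bd$.

\subsubsection{Gluing}

Let $\rho$ be a smooth function of $|\varphi|/|z|$, equal to $0$ on $[0,1/3]$ and to $1$ on $[2/3,1]$. The operator
\[
P=\rho P_1+(1-\rho)P_2-d\rho\wedge S
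\]
is defined on all of $\mathcal B$, and it satisfies
\begin{equation}\label{eq:defect}
\bd_\fl P-P\bd=K\wedge P_1,\qquad K=\tr(\Lambda^{-3})\,d\rho\wedge\det\Theta.
\end{equation}
Since the Euler characteristic of $S^6$ is $2$,
\begin{equation}\label{eq:euler}
\Big|\int_{S^6}\det\Theta\Big|=16\pi^3.
\end{equation}
Up to its normalization, $U_R$ is the pull-back by a dilation followed by $R^{-\deg}$. With the factor $\lambda^{-ab}$, this gives $P^\lambda U_R=U_RP^1$, and likewise for $P_1$.

\subsection{Identification at leading order}

Let $\fl_1\subset\fl$ be a Levi subalgebra, possibly equal to $\fl$. We denote by $I_\lambda$ and $I_\lambda^\fl$ the maps of Section \ref{subsect:eff} for $\fl_1$ inside $\fg$ and inside $\fl$. Set $F_\lambda=F(R^{-1}\sqrt{H^\lambda})$, so that $F_\lambda U_R=U_RF_1$.

\begin{proposition}\label{prop:leading}
The operators $PF_\lambda$ are uniformly bounded from $L^2$ to $L^2_{\rm loc}(\mathcal B)$. For a suitable $C_2$, independent of $\fl_1$, and every $f\in C_c^\infty(Z_1^{\rm reg}\cap\mathcal B)$,
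\[
F_\lambda P^*I^\fl_\lambda f\approx I_\lambda f.
\]
The same holds for $P_1$ where $|\varphi|>|z|/4$.
\end{proposition}

\begin{proof}
Let $w=F_\lambda g_\lambda$ with $\|g_\lambda\|\leq1$.

\smallskip
\textit{Step 1: uniform bounds.} In the variable $\lambda^{1/2}X$, with $X$ bounded, we have $\lambda^{-1}H^\lambda=-\Delta+|\mathbf c|^2+\mathbf m$, where $\nabla\mathbf c$ and $\mathbf m$ are bounded with all their derivatives. We apply interior elliptic estimates on unit balls, with $|\mathbf c|$ as a large parameter. They give $\nabla^nw=O(\lambda^{n/2})$ in $L^2_{\rm loc}$ for every $n$.

A component of $\beta$ of vertical degree $n$ is $O(\lambda^{-1/2}|\eta|^{-n})$, and $n$ is smaller than the real rank of $E$. Moreover, $\beta'=O(\lambda^{-1})$ and $e^{\lambda W_2}\leq e^{-|\eta|^2/C}$. The Sobolev inequality in $\eta\in N_z$ now shows that $P_1w$ and $P_2w$ are $O(1)$, and that $Sw=O(\lambda^{-1/2})$, locally in $L^2$. It also shows that the negligible terms are exponentially small.

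\smallskip
\textit{Step 2: the limit of $w$.} Proposition \ref{prop:quasi} implies $F_\lambda I_\lambda f\approx I_\lambda f$. So it suffices to prove that $\langle Pw,I_\lambda^\fl f\rangle-\langle w,I_\lambda f\rangle\to0$. For $z\in Z_1^{\rm reg}$, $x\in\fk_1^9$ and $\eta\in\fm_1^9$, consider
\[
w_\lambda(z,x,\eta)=\lambda^{-\frac32\dim\fk_1-2\dim\fm_1}\,w(z+\lambda^{-1/3}x+\lambda^{-1/2}\eta).
\]
By Step 1 and equivariance, $w_\lambda$ is bounded in $L^2_{\rm loc}$ with all its $\eta$-derivatives. Along a subsequence it converges weakly, and so do its traces on subspaces of the variable $\eta$.

We multiply the equations $\partial_{[e,X]}w=\sigma(\ad e)w$, $e\in\fm_1$, by $\lambda^{-1/2}$. They show that the limit is constant along $[\fm_1,z]$. Since $\lambda^{-1}H^\lambda w\to0$, the limit is annihilated by $H_z$. It is square-integrable on the slice. Hence it equals $j(z)^{-1/2}U(z,x)\otimes\Omega_z(\eta)$ for some $U$, and $\langle w,I_\lambda f\rangle\to\langle U,f\chi_{\fk_1}\rangle$.

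\smallskip
\textit{Step 3: the limit of $Pw$.} Both $j$ and $\Omega_z$ are products over root planes. Up to a constant, the planes of $\fm$ contribute the factor
\[
\Omega'=\prod_{P_\alpha\subset\fm}|\alpha(z)|^3e^{-|\alpha(z)||\eta_\alpha^\perp|^2/2}\,\omega\big(\alpha(z)/|\alpha(z)|\big).
\]
By Step 1, we may truncate $I^\fl_\lambda f$ to a bounded set of the rescaled variables. We find that $\langle Pw,I^\fl_\lambda f\rangle$ tends to a fixed multiple of $\langle(\rho\tau_1+(1-\rho)\tau_2)U,f\chi_{\fk_1}\rangle$, where, with $\Lambda$ taken at $\lambda=1$,
\[
\tau_1(z)=C_1(\det\Lambda)^{-3}\langle1,\Omega'(0)\rangle,\qquad\tau_2(z)=C_2\int_{E_p}e^{W_2(z,\eta)}\,\Omega'.
\]
By Lemma \ref{lem:vac}, $\langle1,\Omega'(0)\rangle=\prod_\alpha(\alpha(\Phi)^3/16)$. So $\tau_1$ is a nonzero constant.

The form $\Omega'$ is annihilated by the linearization of $\bd$. The localization formula on the single fibre $E_p$ therefore gives $\tau_2=\tau_1$ when $\Lambda$ is invertible, and everywhere by continuity. We choose $C_2$ so that the overall constant is $1$.
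\end{proof}

\section{Computation of the coefficients}\label{sect:coef}

In this section, operators act at $\lambda=1$ before any rescaling. We set
\[
[e]=\limsup_{R\to\infty}\|e\|_{L^2(R<|X|<2R)}.
\]

\subsection{A pairing formula}

\begin{lemma}\label{lem:hodge}
Let $e,e'$ be smooth states with $\bd^*e=0$, $\bd e'=0$ and $[e],[e']<\infty$. Then
\[
\limsup_{R\to\infty}\big|\langle e',\theta_Re\rangle-\langle e',\chi_N\rangle\langle\chi_N,e\rangle\big|\leq C[e][e'].
\]
\end{lemma}

\begin{proof}
The products with $\chi_N$ converge by Proposition \ref{prop:hardy}. Let $\Pi$ be the projector on $\chi_N^\perp$, and $G_t=(H^1+t)^{-1}\Pi$ for $t>0$. The same proposition gives
\[
\|QG_tf\|^2\leq\langle f,G_tf\rangle\leq C\|\langle X\rangle f\|\,\|QG_tf\|.
\]
Take $f=\theta_Re$ and $f'=\theta_{2R}e'$. Since $\Pi$ is the strong limit of $(\bd\bd^*+\bd^*\bd)G_t$ as $t\to0$,
\[
|\langle f',\Pi f\rangle|\leq C\big(\|\langle X\rangle f'\|\|\bd^*f\|+\|\bd f'\|\|\langle X\rangle f\|\big).
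\]
Finally, $\|\langle X\rangle f\|\leq CR([e]+o(1))$ and $\|\bd^*f\|\leq CR^{-1}([e]+o(1))$, and similarly for $f'$.
\end{proof}

\subsection{A growing quasimode}

We fix $a\geq b$ and set
\[
\psi_0=F_1P^*\Psi,\qquad\Psi=(1-\theta(z))\,\zeta(|x|/|z|)\;v(z)\otimes\chi_a\otimes\chi_b.
\]
By Proposition \ref{prop:leading}, $R^{-11/2}U_R\psi_0\approx I_\lambda v$. The adjoint of \eqref{eq:defect} reads
\begin{equation}\label{eq:dpsi}
\bd^*\psi_0=F_1P^*\bd_\fl^*\Psi-F_1P_1^*(K\wedge)^*\Psi.
\end{equation}
The coefficients of $K$ are homogeneous of degree $-10$. Denoting by $K_0$ its value at $x=0$, we get
\begin{equation}\label{eq:small}
R^{9/2}U_RF_1P_1^*(K\wedge)^*\Psi\approx I_\lambda\big((K_0\wedge)^*v\big).
\end{equation}

The first term of \eqref{eq:dpsi} is larger. It comes from the tails of $\chi_a$ and $\chi_b$ on the support of $d\zeta$. Consider a splitting of one of the two blocks. It defines a subalgebra $\fl_1$ with three blocks, and $Z_1=Z\oplus Z''$ with $Z''\simeq\R^9$. Let $u''$ be the corresponding profile given by Proposition \ref{prop:tail}, including the sign due to the reordering of factors. Let $n''=2$ if the two parts are equal, and $n''=1$ otherwise. The function
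\[
f=\frac1{n''}\big(1-\zeta(|z''|/|z|)\big)\,v(z)\otimes u''(z'')
\]
is smooth on $Z_1\setminus0$ and homogeneous of degree $-8$. Moreover, $\bD^*f$ is supported in $Z_1^{\rm reg}\cap\mathcal B$. Propositions \ref{prop:tail} and \ref{prop:leading} give
\begin{equation}\label{eq:source}
U_R\bd^*\psi_0\approx-\sum_{\fl_1}I_\lambda\bD^*f.
\end{equation}

Let $\epsilon>0$. The complement of $Z_1^{\rm reg}$ has codimension nine. So there is a smooth $f_\epsilon$, homogeneous of degree $-8$ and vanishing near this complement, which is $\epsilon$-close to $f$ in $H^1(1<|z|<2)$. We cut $f_\epsilon$ into dyadic pieces, apply Proposition \ref{prop:quasi} to each piece at its own scale, and sum. This produces a smooth state $\psi_1$ with
\[
R^{-1}U_R\psi_1\approx\sum_{\fl_1}I_\lambda f_\epsilon,\qquad U_R\bd^*\psi_1\approx\sum_{\fl_1}I_\lambda\bD^*f_\epsilon.
\]
Set $\psi=\psi_0+\psi_1$ and $e=\bd^*\psi$. Then $[e]\leq C\epsilon$ by \eqref{eq:source}. By Proposition \ref{prop:tail},
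\[
\langle e,\chi_N\rangle=\lim_{R\to\infty}\langle\psi,d\theta_R\wedge\chi_N\rangle=q_{a,b}.
\]

We repeat the construction with the narrower cutoff $\zeta'=\zeta(4\,\cdot)$ and apply $\mathsf R$. This gives $\psi'=\psi'_0+\psi'_1$ and $e'=\bd\psi'$, with $[e']\leq C\epsilon$. Since $\mathsf R\chi_N=\chi_N$, we also have $\langle e',\chi_N\rangle=q_{a,b}$. Lemma \ref{lem:hodge} shows that
\begin{equation}\label{eq:pairing}
B_R(\psi',\psi)=|q_{a,b}|^2+O(\epsilon^2)+o(1),
\end{equation}
where, integrating by parts,
\[
B_R(\psi',\psi):=\langle\bd\psi',\theta_R\bd^*\psi\rangle=\langle d\theta_R\wedge\bd\psi',\psi\rangle=-\langle d\theta_R\wedge\psi',\bd^*\psi\rangle.
\]
The last expression gives $B_R(\psi_1',\psi)=O(\epsilon)+o(1)$. It remains to compute $B_R(\psi_0',\psi_0)$ and $B_R(\psi_0',\psi_1)$.

\subsection{The direct term}

Up to distance one, $\psi_0'$ is supported where $|x|\leq\delta|z|/4$. For large $|z|$, and again up to distance one, the first term of \eqref{eq:dpsi} is supported where $|x|\geq\delta|z|/2$. So only \eqref{eq:small} contributes. By \eqref{eq:gram} and the $\Gamma$-invariance of $\mathsf Rv$,
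\[
B_R(\psi_0',\psi_0)\longrightarrow(1+\delta_{ab})\,\langle K_0\wedge d\theta\wedge\mathsf Rv,\,v\rangle.
\]
At $x=0$ we have $\tr(\Lambda^{-3})=-ab\,\mu^{3/2}\varphi^{-3}$. By \eqref{eq:euler},
\[
\Big|\int_{\R^9}d\theta\wedge d\rho\wedge\det\Theta\wedge\frac{d\varphi}\varphi\Big|=32\pi^4.
\]
Hence there is a phase $\kappa$, independent of $a$ and $b$, such that
\begin{equation}\label{eq:direct}
\lim_{R\to\infty}B_R(\psi_0',\psi_0)=\kappa\,(1+\delta_{ab})\,32\pi^4\,ab\,\mu^{3/2}.
\end{equation}

\subsection{The exchange term}

By \eqref{eq:source} and \eqref{eq:gram}, as $R\to\infty$ and then $\epsilon\to0$, the quantity $B_R(\psi_0',\psi_1)$ tends to
\begin{equation}\label{eq:exchange}
\mathcal E=\sum_{\fl_1',\,\fl_1,\,w}\frac1{n''}\big\langle d\theta\wedge d\zeta'\wedge(\mathsf Rv\otimes u''),\,wf\big\rangle.
\end{equation}
The left entry belongs to the splitting $\fl_1'$ and $f$ to the splitting $\fl_1$. The map $w$ runs over the size-preserving bijections between their blocks.

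\begin{lemma}\label{lem:exchange}
If $a=b$, then $\mathcal E=0$. If $a>b$, let $q''$ and $\mu''=b(a-b)/a$ be the flux and the reduced mass of the splitting of $a$ into $b$ and $a-b$. Then
\[
|\mathcal E|=|q''|^2\Big(1+\frac{b^2}{a^2}\Big)\Big(\frac{\mu}{\mu''}\Big)^{3/2}.
\]
\end{lemma}

\begin{proof}
\textit{Step 1: the contributing terms.} The left entry of \eqref{eq:exchange} is supported near a plane where two of the three clusters coincide. The function $wf$ vanishes near such a plane. If the two planes are the same, the term is zero, because $\zeta=1$ on the support of $\zeta'$.

If the planes differ, the two isolated clusters are distinct, and each has size $a$ or $b$. Their sizes add up to less than $N$. This forces $a>b$ and the sizes $(b,a-b,b)$. For $a\neq2b$ there is one such $w$, and $n''=1$.

For $a=2b$ there are four, and each entry carries a factor $1/2$. The four terms are equal. Indeed, $u''$ is invariant under the exchange of the two parts of the split block, and by Proposition \ref{prop:leading} this exchange acts in the same way for $I^\fl_\lambda$ and $I_\lambda$. In both cases we are left with one term without prefactor. For small $\delta$, the cutoff in $wf$ equals $1$ on the relevant support.

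\smallskip
\textit{Step 2: reduction to a period.} Let $*$ be the antilinear Hodge star of the exterior algebra. It maps $v$ to $\varphi$. It maps $u''$ to a $\bD$-closed form whose coefficient of $dp_1\wedge\dots\wedge dp_7$ is that of $u''$, up to a phase. So $*u''$ has the periods described in Lemma \ref{lem:period}.

Let $z^{(1)},z^{(2)}\in\R^9$ be the normal coordinates to the two planes, with complex parts $\nu_1,\nu_2$. Let $\varphi_1,\varphi_2$ be the complex coordinates along the planes, and $\vartheta$ the angle between them. For suitable orientations,
\[
\varphi_1=\frac{\nu_2-\nu_1\cos\vartheta}{\sin\vartheta},\qquad\varphi_2=\frac{\nu_1-\nu_2\cos\vartheta}{\sin\vartheta}.
\]
The unit holomorphic volume form is $d\nu_1\wedge d\nu_2/\sin\vartheta$. A common level set of $\theta$ and $\zeta'$ is homologous, off the two planes, to $\{|z^{(1)}|=|z^{(2)}|=1\}$. By Stokes' formula,
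\[
|\mathcal E|=\frac1{\sin\vartheta}\Big|\int_{S^8\times S^8}\varphi_1\varphi_2\;u''(z^{(1)})\wedge d\nu_1\wedge(*u'')(z^{(2)})\wedge d\nu_2\Big|.
\]
By Lemma \ref{lem:period}, only the coefficient of $\nu_1\nu_2$ in $\varphi_1\varphi_2$ contributes. Thus
\[
|\mathcal E|=|q''|^2\,\frac{1+\cos^2\vartheta}{\sin^3\vartheta}.
\]
For the sizes $(b,a-b,b)$ we have $\cos\vartheta=b/a$, and so $\sin^2\vartheta=\mu''/\mu$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:channels}]
By Proposition \ref{prop:tail}, it remains to prove \eqref{eq:q}. Equations \eqref{eq:pairing}, \eqref{eq:direct} and \eqref{eq:exchange} give
\[
|q_{a,b}|^2=\kappa\,(1+\delta_{ab})\,32\pi^4ab\,\mu^{3/2}+\mathcal E.
\]
When $a=b$ we have $\mathcal E=0$. This forces $\kappa=1$ and proves \eqref{eq:q} in that case, in particular for $N=2$.

For $a>b$ we argue by induction on $N$. We have $|q''|^2=16\pi^4a^2(\mu'')^{3/2}$. By Lemma \ref{lem:exchange}, there is a phase $\kappa'$ such that
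\[
|q_{a,b}|^2=16\pi^4\mu^{3/2}\big(2ab+\kappa'(a^2+b^2)\big).
\]
The left side is real and nonnegative, and $a^2+b^2>2ab$. Hence $\kappa'=1$, and the bracket equals $N^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Theorem \ref{thm:channels} and \eqref{eq:gram} on dyadic shells. The sum over the shells is dominated by a geometric series, because the $m_j$ are bounded. Since $|S^8|=32\pi^4/105$,
\[
\lim_{R\to\infty}R^9\int_{|X|>R}|\chi_N|^2=\sum_{a\geq b}\frac{|c_{a,b}|^2}{1+\delta_{ab}}\cdot\frac{|S^8|}9=\sum_{a\geq b}\frac{420\,N^2\mu^{3/2}}{1+\delta_{ab}}.
\]
This is the announced value. It is finite and positive, which gives the statement on moments.
\end{proof}

\appendix
\section{The fermionic vacuum of a root plane}\label{app}

\begin{lemma}\label{lem:vac}
Let $(P_\alpha,J)$ be an oriented Euclidean plane and $n=(p,\varphi)\in S^8$. The lowest eigenvalue of $2i\sigma(J\otimes\gamma(n))$ on $\cS(P_\alpha)$ is $-16$, and it is simple. It has a unit eigenvector $\omega(n)$ that is $\Spin(9)$-equivariant and fixed by the rotations of $P_\alpha$. This vector satisfies $\langle\omega,d\omega\rangle=0$ and, with a fixed sign,
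\begin{equation}\label{eq:twopoint}
\langle\omega,c(w)c(w')\omega\rangle=\langle w,w'\rangle\pm i\langle(J\otimes\gamma(n))w,w'\rangle.
\end{equation}
In the model of Section \ref{subsect:forms} it is an even form, and its constant phase can be chosen so that $\langle1,\omega(n)\rangle=\varphi^3/16$.
\end{lemma}

\begin{proof}
The operator $J\otimes\gamma(n)$ is a complex structure on $\R^{32}$, and $\omega(n)$ is its Fock vacuum. This gives the eigenvalue and \eqref{eq:twopoint}. The charge of the vacuum under $J\otimes1$ is proportional to $\tr\gamma(n)=0$. The stabilizer $\Spin(8)$ of $n$ has no nontrivial character, so an equivariant choice exists. Then $\langle\omega,d\omega\rangle$ is an invariant $1$-form on $S^8$, hence zero.

The form $1$ is the Fock vacuum annihilated by $P_\alpha\otimes\mathcal L$, where $\mathcal L\subset\C^{16}$ is spanned by $1\otimes s$ and the $o_k\otimes\bar s$. The squared overlap of two Fock vacua is the product of the cosines of the principal angles between their annihilators. Diagonalizing $J$, we obtain
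\[
|\langle1,\omega(n)\rangle|^2=\prod_\pm\det\big(\tfrac12(1\pm\gamma_{\mathcal L})\big)^{1/2},
\]
where $\gamma_{\mathcal L}$ is the compression of $\gamma(n)$ to $\mathcal L$. This compression is $-i\,p\times$ on the span of the $o_k\otimes\bar s$, and zero on $1\otimes s$. Its eigenvalues are $\pm|p|$, three times each, and $0$ twice. Hence $|\langle1,\omega(n)\rangle|^2=2^{-8}|\varphi|^6$. In particular, the Fock vacuum $\omega$ is even.

Finally, $\langle1,\omega(n)\rangle$ is a matrix coefficient of a finite-dimensional representation, so it is a polynomial on $S^8$. It is invariant under $G_2=\operatorname{Aut}(\mathbb O)$, so it is a polynomial in $\varphi$ and $\bar\varphi$. Its modulus forces it to be a multiple of $\varphi^j\bar\varphi^{3-j}$. The weight $e^{3it}$ of the form $1$ gives $j=3$.
\end{proof}

\end{document}
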